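\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\zn}{\mathcal{Z}_n(M;\mathbb{Z}_2)}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\tx}{\tilde X}
\newcommand{\ty}{\tilde Y}
\newcommand{\tz}{\tilde Z}
\newcommand{\sd}{\,\triangle\,}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\vol}{Vol}

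\title{\textbf{The volume spectrum is sub-additive and almost concave}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the volume spectrum of every closed Riemannian manifold satisfies $\om_{k+m}\le\om_k+\om_m$ for all $k,m\ge 0$. More generally, $\om_p+\om_{k+m+1-p}\le\om_k+\om_m+\om_1$ whenever $0\le p\le\min\{k,m\}$, and $\om_1$ equals the one-parameter Almgren--Pitts width. The same statements hold for the $\ve$-phase-transition spectrum. It follows that the volume spectrum lies within $\om_1$ of a concave function, which is optimal. The method also gives a power-saving error term in the Weyl law on every closed manifold, and a bounded error term on flat tori of every dimension.
\end{abstract}

\section{Introduction}

Let $(M^{n+1},g)$, $n\ge1$, be a closed, connected Riemannian manifold. The eigenvalues of its Laplacian are min-max values of the Rayleigh quotient over finite-dimensional spaces of functions. Gromov \cite{Gro88,Gro03} proposed a non-linear counterpart, in which functions give way to mod $2$ hypercycles and the Rayleigh quotient to area. The resulting numbers $0=\om_0<\om_1\le\om_2\le\dots$ form the \emph{volume spectrum} (see Section \ref{s.vol}). By Almgren--Pitts theory, when $n\geq 2$ they are areas of minimal hypersurfaces, counted with multiplicity.

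The order of growth of $\om_p$ was found by Gromov and Guth \cite{Gro03,Gut09}. Liokumovich, Marques and Neves \cite{LMN18} then proved the Weyl law
\begin{equation}\label{e.weyl}
\lim_{p\to\infty}\om_p\,p^{-\frac1{n+1}}=\alpha,\qquad \alpha:=a(n)\vol(M,g)^{\frac n{n+1}},
\end{equation}
where $a(n)>0$ depends only on $n$. Growth estimates of this kind drive the solution of Yau's conjecture on minimal hypersurfaces \cite{MN17,IMN18,Son23}. The Weyl law has since been extended to higher codimension \cite{GL25,Wu26} and to anisotropic integrands \cite{DH26}. The whole spectrum has been computed for a few surfaces. Chodosh and Mantoulidis \cite{CM23} showed that
\begin{equation}\label{e.sphere}
\om_p(S^2)=2\pi\lfloor\sqrt p\rfloor .
\end{equation}
Marx-Kuo \cite{MK26} treated the hemisphere. Sun \cite{Sun26} treated flat $2$-tori and their finite quotients, and announced fine asymptotics for them.

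Less is known about how the widths of one manifold constrain each other. Dey \cite{Dey20} proved that
\begin{equation}\label{e.dey}
\om_{k+m+1}\le\om_k+\om_m+W,
\end{equation}
where $W\ge\om_1$ is the one-parameter Almgren--Pitts width. We know of no later improvement of \eqref{e.dey}. One would like to have plain sub-additivity, which holds for the elementary capacities of Hutchings \cite{Hut22} in symplectic geometry. The obvious attempt is to add a $k$-sweepout and an $m$-sweepout mod $2$. For parameter spaces of dimensions $k$ and $m$, however, the sum is a $(k+m)$-sweepout only if $\binom{k+m}{k}$ is odd. Our main theorem gives sub-additivity for all $k$ and $m$, as one case of a stronger inequality.

\begin{thm}\label{t.main}
Let $(M,g)$ be a closed, connected Riemannian manifold. Then $W=\om_1$, and
\begin{equation}\label{e.sub}
\om_{k+m}\le\om_k+\om_m\qquad\text{for all }k,m\ge0.
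\end{equation}
More generally, for all $k,m\ge0$ and $0\le p\le\min\{k,m\}$,
\begin{equation}\label{e.four}
\om_p+\om_{k+m+1-p}\le\om_k+\om_m+\om_1 .
\end{equation}
\end{thm}

The case $p=0$ of \eqref{e.four} is \eqref{e.dey}, and the case $p=1$ is \eqref{e.sub}. By \eqref{e.sphere}, equality holds in \eqref{e.four} on $S^2$ when $k=m=p=j^2-1$, so the term $\om_1$ cannot be reduced. The inequality \eqref{e.sub} is sharp for every $n$, $k$ and $m$ (Remark \ref{r.sharp}).

Dey also proved the analogue of \eqref{e.dey} for the $\ve$-phase-transition spectrum $\{c_\ve(p)\}$ of Gaspar and Guaraco \cite{GG18}. There $W$ is replaced by Guaraco's mountain-pass value $\gamma_\ve$ \cite{Gua18} (see Section \ref{s.ac}). Our improvement holds in this setting too, for each fixed $\ve$.

\begin{thm}\label{t.ac}
For every $\ve>0$ we have $\gamma_\ve=c_\ve(1)$, and
\[
c_\ve(p)+c_\ve(k+m+1-p)\le c_\ve(k)+c_\ve(m)+c_\ve(1)\qquad\text{for }0\le p\le\min\{k,m\}.
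\]
In particular, $c_\ve(k+m)\le c_\ve(k)+c_\ve(m)$ for all $k,m\ge0$.
\end{thm}

The sequence \eqref{e.sphere} is not concave. Inequality \eqref{e.four} implies that no volume spectrum is further from being concave than this one, in units of $\om_1$. As a result, the Weyl law can be localized to short intervals.

\begin{cor}\label{c.concave}
Let $\hat\om$ be the least concave function on $[0,\infty)$ with $\hat\om(p)\ge\om_p$ for all $p$. Then
\begin{equation}\label{e.concave}
\om_p\le\hat\om(p)\le\hat\om(p+1)\le\om_p+\om_1\qquad\text{for all }p\ge0.
\end{equation}
For each $\eta>0$ there is $p_0$ such that, for all $q\ge p\ge p_0$,
\begin{equation}\label{e.short}
\Big|\om_q-\om_p-\alpha\big(q^{\frac1{n+1}}-p^{\frac1{n+1}}\big)\Big|\le\om_1+\eta\big(q^{\frac1{n+1}}-p^{\frac1{n+1}}\big).
\end{equation}
In particular, if $q\ge p$ and $\om_q=\om_p$, then $q-p\le\big((n+1)\om_1/\alpha+o(1)\big)\,p^{\frac n{n+1}}$ as $p\to\infty$.
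\end{cor}

On $S^2$ the last bound reads $q-p\le(2+o(1))\sqrt p$, and this is attained. Our method also bounds the error in \eqref{e.weyl}. As far as we know, no rate of convergence was previously available for general manifolds.

\begin{thm}\label{t.weyl}
There is a constant $C=C(M,g)$ such that
\[
\big|\om_p-\alpha\,p^{\frac1{n+1}}\big|\le C\,p^{\frac1{3(n+1)}}(\log p)^{\frac23}\qquad\text{for all }p\ge2.
\]
If $(M,g)$ is a flat torus of any dimension, then $\big|\om_p-\alpha\,p^{\frac1{n+1}}\big|\le C$ for all $p$.
\end{thm}

We do not know whether the error is bounded on every closed manifold. By \eqref{e.sphere}, it need not tend to zero.

The proofs start from Dey's construction, which builds on an argument of Marques and Neves \cite{MN21}. Let $E$ and $F$ range over two sweepouts, and let $G$ move from $M$ to $\emptyset$. Then the sets $A=(E\cap G)\cup(F\setminus G)$ form a $(k+m+1)$-sweepout. The new ingredient is a companion set $B=(G\setminus F)\cup(E\setminus G)$. The perimeters of $A$ and $B$ \emph{together} are at most the sum of the perimeters of $E$, $F$ and $G$. So $B$ is small wherever $A$ is large, and those parameters can be discarded at a controlled topological cost. For Theorem \ref{t.weyl} we keep both sets, and regard $(A,B)$ as a sweepout of two copies of a domain.

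\section{Notation and Preliminaries}

\subsection{Caccioppoli sets}

A \emph{region} is a non-empty open subset $\Om$ of a closed, connected Riemannian $(n+1)$-manifold. It may be disconnected, and it may be the whole manifold. Bounded open subsets of $\R^{n+1}$ are regions, since they embed isometrically in flat tori.

For $E\subset\Om$ we write $|E|$ for the volume, $E^c=\Om\setminus E$ for the complement, and $P(E)=P(E,\Om)$ for the perimeter relative to $\Om$. Let $\cC(\Om)$ be the space of sets of finite perimeter in $\Om$, modulo null sets. We use the following standard facts \cite[Chapter 3]{AFP00}, \cite[Proposition 1.4]{MPPP07}. Total variation is lower semicontinuous in $L^1$. For $E\in\cC(\Om)$ there are locally Lipschitz functions $u_i:\Om\to[-1,1]$ with
\begin{equation}\label{e.approx}
u_i\to2\chi_E-1\ \text{ in }L^1(\Om),\qquad\int_\Om|\nabla u_i|\to2P(E).
\end{equation}
Finally, $P(E^c)=P(E)$ and
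\begin{equation}\label{e.submod}
P(E\cap F)+P(E\cup F)\le P(E)+P(F).
\end{equation}
Applying \eqref{e.submod} to $E$ and $F^c$ gives $P(E\sd F)\le P(E)+P(F)$. Hence $|E\sd F|+P(E\sd F)$ is a metric on $\cC(\Om)$. \emph{Unless stated otherwise, $\cC(\Om)$ carries this metric.}

\begin{lem}\label{l.cont}
The perimeter and the operations of complement, intersection and union are continuous on $\cC(\Om)$.
\end{lem}

\begin{proof}
We have $|P(E)-P(F)|\le P(E\sd F)$, and complementation is an isometry. So it suffices to treat intersections. Let $E_i\to E$ and $F_i\to F$, and put $D_i=E_i\sd E$, $D_i'=F_i\sd F$. Then
\[
(E_i\cap F_i)\sd(E\cap F)=(D_i\cap F)\sd(D_i'\cap E)\sd(D_i\cap D_i').
\]
The three sets on the right have volume tending to $0$. By \eqref{e.submod}, $P(D_i\cap D_i')\to0$ and
\[
P(D_i\cap F)\le P(D_i)+P(F)-P(D_i\cup F).
\]
Since $D_i\cup F\to F$ in $L^1$, lower semicontinuity gives $P(D_i\cap F)\to0$. In the same way, $P(D_i'\cap E)\to0$.
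\end{proof}

\subsection{The space of hypercycles and the volume spectrum}\label{s.vol}

Let $\zn$ be the space of mod $2$ boundaries in $M$, with the flat topology, and let $\mathbf M$ denote mass. When $\cC(M)$ is given the $L^1$ topology, $\partial:\cC(M)\to\zn$ is a double cover. Its class $\bar\lambda$ generates the ring $H^*(\zn;\Z_2)=\Z_2[\bar\lambda]$; see \cite{MN21}. A continuous map $\Phi$ from a finite complex to $\zn$ is a \emph{$p$-sweepout} if $\Phi^*\bar\lambda^p\ne0$. It has \emph{no concentration of mass} if the mass of $\Phi(x)$ in balls of radius $r$ tends to $0$ with $r$, uniformly in $x$ and in the ball.

The width $\om_p$ is the infimum of $\sup\mathbf M\circ\Phi$ over all $p$-sweepouts with no concentration of mass. The width $W$ is the infimum of $\sup\mathbf M\circ\partial\Lambda$ over all $L^1$-continuous paths $\Lambda$ from $M$ to $\emptyset$ such that $\partial\Lambda$ has no concentration of mass. Each such $\partial\Lambda$ is a $1$-sweepout, so $\om_1\le W$.

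We will work on the double cover. A \emph{$\Z_2$-complex} is a finite simplicial complex $\tx$ with a free simplicial involution $x\mapsto-x$. We write $X$ for the quotient and $\lambda\in H^1(X;\Z_2)$ for the class of the cover. Let $\cK_p$ be the family of $\Z_2$-complexes with $\lambda^p\ne0$. Thus $\cK_0$ consists of the non-empty ones, and $\tx\in\cK_1$ if and only if some $x$ can be joined to $-x$ by a path. The relative cup product gives the Lusternik--Schnirelmann principle: for invariant subcomplexes $\tx_1$ and $\tx_2$,
\begin{equation}\label{e.LS}
\tx_1\cup\tx_2\in\cK_{p+q}\quad\Longrightarrow\quad\tx_1\in\cK_p\ \text{ or }\ \tx_2\in\cK_q .
\end{equation}
Call $\Phi:\tx\to\cC(\Om)$ \emph{odd} if it is continuous and $\Phi(-x)=\Phi(x)^c$. For a region $\Om$, define
\begin{equation}\label{e.def}
\om_p(\Om)=\inf\big\{\max P\circ\Phi\ :\ \tx\in\cK_p,\ \Phi:\tx\to\cC(\Om)\text{ odd}\big\}.
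\end{equation}
This is non-decreasing in $p$. The family $\{\emptyset,\Om\}$ shows that $\om_0(\Om)=0$.

\begin{pro}\label{p.same}
$\om_p(M)=\om_p$ for all $p\geq1$.
\end{pro}

\begin{proof}
We use two results from \cite[Lemma 2.7 and Corollary 2.13]{LMN18}. Mass-continuous maps have no concentration of mass, and $\om_p$ is unchanged if only mass-continuous $p$-sweepouts are allowed.

Note that $\mathbf M(\partial E-\partial F)=P(E\sd F)$. So an odd map on $\tx$ descends to a mass-continuous map $X\to\zn$ that pulls $\bar\lambda$ back to $\lambda$. Conversely, pulling back the cover $\partial$ along a mass-continuous $p$-sweepout gives a complex in $\cK_p$ and an odd map on it.
\end{proof}

Restriction to a subregion preserves odd maps and does not increase perimeter. In particular, $\om_p(\Om)$ is finite for every region.

\subsection{The phase-transition spectrum}\label{s.ac}

Fix a smooth, bounded, even double-well potential $W_*\ge0$. It vanishes exactly at $\pm1$, and its only critical points are $0$ and $\pm1$. The Allen--Cahn energy
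\[
E_\ve(u)=\int_M\frac\ve2|\nabla u|^2+\frac{W_*(u)}\ve
\]
is even and continuous on $H^1(M)$. The number $c_\ve(p)$ is the infimum of $\max E_\ve\circ h$ over all $\tx\in\cK_p$ and all continuous $h:\tx\to H^1(M)\setminus\{0\}$ with $h(-x)=-h(x)$. In particular, $c_\ve(0)=0$. The number $\gamma_\ve$ is the infimum of $\max E_\ve$ over all paths in $H^1(M)$ from $1$ to $-1$.

As in \cite{Dey20}, one may allow $h$ to take the value $0$. Indeed, linear interpolation on a fine invariant subdivision approximates $h$ uniformly by an odd map into a finite-dimensional subspace $V$. Adding a small multiple of an odd map from $\tx$ to the unit sphere of $V^\perp$ removes the zeros. The energy changes by an arbitrarily small amount.

The operations $\max$ and $\min$ are continuous on $H^1(M)$. Truncation at $\pm1$ is odd and does not increase $E_\ve$. We may therefore assume that all functions take values in $[-1,1]$.

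\subsection{Joins and mapping tori}

The join $\tx*\ty$ is the quotient of $\tx\times\ty\times[0,1]$ in which the end $t=0$ is collapsed onto $\tx$ and the end $t=1$ onto $\ty$. We will also use the mapping torus
\[
T(\tx)=\big(\tx\times\tx\times[0,1]\big)\big/\,(x,y,1)\sim(-y,x,0).
\]
With the involution $(x,y,t)\mapsto(-x,-y,t)$, both spaces can be triangulated as $\Z_2$-complexes. The first half of the next lemma is well known and is also proved in \cite{Dey20}.

\begin{lem}\label{l.join}
If $\tx\in\cK_k$ and $\ty\in\cK_m$, then $\tx*\ty\in\cK_{k+m+1}$ and $T(\tx)\in\cK_{2k+1}$.
\end{lem}

\begin{proof}
Call a $\Z_2$-complex $\tz$ an \emph{$l$-cycle} if it is a union of $l$-simplices and each $(l-1)$-simplex is a face of an even number of them. Then $Z$ has a mod $2$ fundamental class $[Z]$. Let $f:\tz\to S^l$ be equivariant. Call $\zeta\in S^l$ \emph{regular} if, near each point of $f^{-1}(\zeta)$, the map $f$ is a homeomorphism onto an open set. The number $\langle\lambda^l,[Z]\rangle$ is the mod $2$ degree of the induced map $Z\to\mathbb{RP}^l$. So it is the parity of $\#f^{-1}(\zeta)$ for any regular $\zeta$.

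Passing to the subcomplex that lies over the support of a suitable simplicial cycle, we may assume that $\tx$ is a $k$-cycle with $\langle\lambda^k,[X]\rangle=1$. Send the vertices of $\tx$ equivariantly to generic vectors in $\R^{k+1}$, extend linearly, and normalize. This gives an equivariant map $\phi:\tx\to S^k$ that embeds each simplex. Every $\xi\in S^k$ outside the image of the $(k-1)$-skeleton is regular, and so has an odd number of preimages. Choose $\psi:\ty\to S^m$ in the same way.

The join is a $(k+m+1)$-cycle. Under $\phi*\psi:\tx*\ty\to S^k*S^m=S^{k+m+1}$, a generic point is regular, and its preimage is a product of two sets of odd cardinality. This proves the first claim.

The torus $T(\tx)$ is a $(2k+1)$-cycle. Define an equivariant map from it to the unit sphere of $\mathbb C^{k+1}$ by
\[
f(x,y,t)=2^{-1/2}e^{i\pi t/2}\big(\phi(x)+i\phi(y)\big).
\]
This respects the gluing. For the complex bilinear dot product,
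\[
f\cdot f=i\,e^{i\pi t}\,\phi(x)\cdot\phi(y).
\]
Hence, where $\phi(x)\cdot\phi(y)\ne0$, the value of $f$ determines $t$ modulo $1$. If $0<t<1$, it then determines $\phi(x)$ and $\phi(y)$.

Choose generic $\xi,\xi'\in S^k$ with $\xi\cdot\xi'\ne0$, and let $\zeta=2^{-1/2}e^{i\pi/4}(\xi+i\xi')$. Then
\[
f^{-1}(\zeta)=\phi^{-1}(\xi)\times\phi^{-1}(\xi')\times\{\tfrac12\},
\]
which has odd cardinality. Near each of these points $f$ is injective, so $\zeta$ is regular by invariance of domain.
\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.main}

We work in an arbitrary region $\Om$, and write $\om_p$ for $\om_p(\Om)$ in this section. By Proposition \ref{p.same}, the theorem is the case $\Om=M$. The proof has four parts.

\textbf{Part 1.} We prove the perimeter inequality on which everything rests. For real $u,v,w$, put
\[
\theta(u,v,w)=\max\big\{\min\{u,w\},\ \min\{v,-w\},\ \min\{u,v\}\big\},\qquad\theta'(u,v,w)=\theta(-v,u,w).
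\]
The function $\theta$ is the one used in \cite{Dey22,Dey20}, written differently. If $\med$ denotes the median of three numbers, then
\begin{equation}\label{e.med}
\theta(u,v,w)=\med(u,v,w)\ \text{ if }u\ge v,\qquad\theta(u,v,w)=\med(u,v,-w)\ \text{ if }u\le v.
\end{equation}
Hence $\theta$ and $\theta'$ change sign when $(u,v)$ is replaced by $(-u,-v)$. Also, $\theta(u,v,1)=u$ and $\theta(u,v,-1)=v$ for $u,v\in[-1,1]$.

\begin{lem}\label{l.point}
At every point of $\R^3$, the functions $\theta$ and $\theta'$ agree, up to sign, with two different coordinate functions.
\end{lem}

\begin{proof}
After replacing $(u,v)$ by $(-u,-v)$ if necessary, we have $u\ge|v|$ or $v\ge|u|$. In both cases $\theta'=\med(-v,u,-w)$. By \eqref{e.med}, the pair $(\theta,\theta')$ takes the following values.
\[
\begin{array}{c|cccc}
u\ge|v| & w\le-u & -u\le w\le v & v\le w\le u & u\le w\\ \hline
(\theta,\theta') & (v,u) & (v,-w) & (w,-v) & (u,-v)
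\end{array}
\]
\[
\begin{array}{c|cccc}
v\ge|u| & w\le-v & -v\le w\le-u & -u\le w\le v & v\le w\\ \hline
(\theta,\theta') & (v,u) & (-w,u) & (u,-w) & (u,-v)
\end{array}
\]
Each entry involves two different coordinates.
\end{proof}

For $E,F,G\in\cC(\Om)$, define
\[
A(E,F,G)=(E\cap G)\cup(F\setminus G),\qquad B(E,F,G)=A(F^c,E,G).
\]
Both maps are continuous by Lemma \ref{l.cont}. Both sets are replaced by their complements when $(E,F)$ is replaced by $(E^c,F^c)$. Moreover,
\begin{equation}\label{e.ends}
(A,B)=(E,F^c)\ \text{ if }G=\Om,\qquad(A,B)=(F,E)\ \text{ if }G=\emptyset .
\end{equation}

\begin{pro}\label{p.pair}
$P\big(A(E,F,G)\big)+P\big(B(E,F,G)\big)\le P(E)+P(F)+P(G)$.
\end{pro}

\begin{proof}
Let $u_i,v_i,w_i$ approximate $E,F,G$ as in \eqref{e.approx}. Put $a_i=\theta(u_i,v_i,w_i)$ and $b_i=\theta'(u_i,v_i,w_i)$. Since $\theta$ is Lipschitz, $a_i\to2\chi_A-1$ and $b_i\to2\chi_B-1$ in $L^1$.

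By Lemma \ref{l.point}, $\Om$ is covered by finitely many measurable sets, on each of which $a_i$ and $b_i$ agree up to sign with two different members of the list $u_i,v_i,w_i$. Two Sobolev functions have the same gradient almost everywhere on the set where they agree. Hence
\[
|\nabla a_i|+|\nabla b_i|\le|\nabla u_i|+|\nabla v_i|+|\nabla w_i|\quad\text{a.e.}
\]
Integrate, and use lower semicontinuity.
\end{proof}

\textbf{Part 2.} We show that a loop can be traded for a path from $\Om$ to $\emptyset$ at no cost. The tool is a lemma of Borsuk--Ulam type.

\begin{lem}\label{l.annulus}
Let $f$ be continuous on $(\R/2\Z)\times[0,1]$, and suppose that $f(s,r)+f(s+1,r)\le2L$ everywhere. For every $\de>0$, there is a path from $\{r=0\}$ to $\{r=1\}$ along which $f\le L+\de$.
\end{lem}

\begin{proof}
The function $h(s,r)=f(s,r)-f(s+1,r)$ changes sign under $s\mapsto s+1$. Choose $h_1$ with the same symmetry and with $|h-h_1|\le2\de$, such that $h_1$ is piecewise linear on an invariant triangulation and non-zero at its vertices.

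The zero set of $h_1$ descends to a compact $1$-manifold in the annulus $(\R/\Z)\times[0,1]$, whose boundary lies on the boundary of the annulus. Since $h_1(s+1,0)=-h_1(s,0)$, this manifold has an odd number of endpoints on $\{r=0\}$. So one of its arcs joins $\{r=0\}$ to $\{r=1\}$. Along a lift of this arc, $2f\le2L+h\le2L+2\de$.
\end{proof}

\begin{pro}\label{p.path}
For every $\de>0$, there is a continuous path $\Lambda:[0,1]\to\cC(\Om)$ with $\Lambda(0)=\Om$, $\Lambda(1)=\emptyset$ and $P\circ\Lambda\le\om_1+\de$.
\end{pro}

\begin{proof}
By \eqref{e.def}, there is a loop $E_s$, $s\in\R/2\Z$, with $E_{s+1}=E_s^c$ and $P(E_s)\le L:=\om_1+\de/2$. The function $f(s,r)=P(E_s\cap E_{s+r})$ is continuous by Lemma \ref{l.cont}. By \eqref{e.submod},
\[
f(s,r)+f(s+1,r)=P(E_s\cap E_{s+r})+P(E_s\cup E_{s+r})\le2L .
\]
The set $E_s\cap E_{s+r}$ equals $E_s$ when $r=0$, and it is empty when $r=1$. So Lemma \ref{l.annulus} gives a path from some $E_{s_0}$ to $\emptyset$ with perimeter at most $\om_1+\de$. Its complement, run backwards, goes from $\Om$ to $E_{s_0+1}$. Join these two paths by the part of the loop between $E_{s_0+1}$ and $E_{s_0}$.
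\end{proof}

When $\Om=M$, the path $\partial\Lambda$ is mass-continuous, so it has no concentration of mass. Hence $W\le\om_1$, and therefore $W=\om_1$.

\textbf{Part 3.} Fix $0\le p\le\min\{k,m\}$ and $\de>0$. Choose $\tx\in\cK_k$, $\ty\in\cK_m$ and odd maps $\Phi_1:\tx\to\cC(\Om)$, $\Phi_2:\ty\to\cC(\Om)$ with
\[
P\circ\Phi_1\le\om_k+\de,\qquad P\circ\Phi_2\le\om_m+\de .
\]
Let $\Lambda$ be the path given by Proposition \ref{p.path}. Let $\tz=\tx*\ty$, which lies in $\cK_{k+m+1}$ by Lemma \ref{l.join}. Define
\[
\Psi(x,y,t)=A\big(\Phi_1(x),\Phi_2(y),\Lambda(t)\big),\qquad\Psi'(x,y,t)=B\big(\Phi_1(x),\Phi_2(y),\Lambda(t)\big).
\]
By \eqref{e.ends}, $\Psi$ is a well-defined odd map on $\tz$, equal to $\Phi_1$ on $\tx$ and to $\Phi_2$ on $\ty$. The map $\Psi'$ need not descend to the two ends of the join. It is, however, well defined and odd on the open set $\tz^\circ=\{0<t<1\}$. By Proposition \ref{p.pair},
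\begin{equation}\label{e.sum}
P\circ\Psi+P\circ\Psi'\le L:=\om_k+\om_m+\om_1+3\de\qquad\text{on }\tz^\circ .
\end{equation}

\textbf{Part 4.} Put $s=L-\om_p$. Since $p\le\min\{k,m\}$, we have $s\ge\max\{\om_k,\om_m\}+3\de$. Hence $P\circ\Psi<s$ on both ends of the join.

Subdivide $\tz$ invariantly, so that the continuous function $P\circ\Psi$ oscillates by at most $\de$ on each simplex. Let $\tz_1$ be the union of the closed simplices on which $P\circ\Psi>s$ everywhere. Let $\tz_2$ be the union of all the other closed simplices. Both are invariant subcomplexes, and $P\circ\Psi\le s+\de$ on $\tz_2$.

The compact set $\tz_1$ lies in $\tz^\circ$, so $\Psi'$ is an odd map on it. By \eqref{e.sum}, $P\circ\Psi'<\om_p$ on $\tz_1$. The definition \eqref{e.def} then forces $\tz_1\notin\cK_p$. (For $p=0$ this says that $\tz_1$ is empty.) By \eqref{e.LS}, $\tz_2\in\cK_{k+m+1-p}$. Therefore
\[
\om_{k+m+1-p}\le\max_{\tz_2}P\circ\Psi\le\om_k+\om_m+\om_1-\om_p+4\de .
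\]
Letting $\de\to0$ proves \eqref{e.four}. Taking $p=1$ gives \eqref{e.sub} for $k,m\ge1$, and \eqref{e.sub} is trivial if $k=0$ or $m=0$. \qed

\section{Proof of Theorem \ref{t.ac}}

We follow Section \ref{s.main}, using the conventions of Section \ref{s.ac}.

The functions $\theta$ and $\theta'$ are built from $\max$ and $\min$, so they define continuous maps $H^1(M)^3\to H^1(M)$. The energy density is non-negative and even. Lemma \ref{l.point} therefore gives, as in the proof of Proposition \ref{p.pair},
\begin{equation}\label{e.acpair}
E_\ve\big(\theta(u,v,w)\big)+E_\ve\big(\theta'(u,v,w)\big)\le E_\ve(u)+E_\ve(v)+E_\ve(w).
\end{equation}

A path from $1$ to $-1$, followed by its negative, is an odd map of a circle. Hence $c_\ve(1)\le\gamma_\ve$.

For the converse, take a loop $u_s$, $s\in\R/2\Z$, with $u_{s+1}=-u_s$, $|u_s|\le1$ and $E_\ve(u_s)\le L:=c_\ve(1)+\de$. Put $f(s,r)=E_\ve(\min\{u_s,u_{s+r}\})$. Then
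\[
f(s,r)+f(s+1,r)=E_\ve(\min\{u_s,u_{s+r}\})+E_\ve(\max\{u_s,u_{s+r}\})=E_\ve(u_s)+E_\ve(u_{s+r})\le2L .
\]
Lemma \ref{l.annulus} gives a path of energy at most $L+\de$ from some $u_{s_0}$ to some $-|u_{s_1}|$. Continue it to $-1$ by the functions $-\max\{|u_{s_1}|,\tau\}$, $0\le\tau\le1$. The energy does not increase along this last piece, because $W_*$ is decreasing on $[0,1]$. Now combine the resulting path, its negative, and half of the loop. This joins $1$ to $-1$ with energy at most $L+\de$. Hence $\gamma_\ve=c_\ve(1)$.

Finally, choose odd maps $h_1$ on $\tx\in\cK_k$ and $h_2$ on $\ty\in\cK_m$, and a path $w$ from $1$ to $-1$. Take them to consist of functions with values in $[-1,1]$, and to have energies at most $c_\ve(k)+\de$, $c_\ve(m)+\de$ and $c_\ve(1)+\de$. Define
\[
\Psi(x,y,t)=\theta\big(h_1(x),h_2(y),w(t)\big),\qquad\Psi'(x,y,t)=\theta'\big(h_1(x),h_2(y),w(t)\big).
\]
Then $\Psi$ is a continuous odd map on $\tx*\ty$ that restricts to $h_1$ and $h_2$ on the ends. The map $\Psi'$ is continuous and odd on $\{0<t<1\}$. By \eqref{e.acpair}, the sum of their energies is at most $c_\ve(k)+c_\ve(m)+c_\ve(1)+3\de$. Part 4 of Section \ref{s.main} now applies word for word, with $E_\ve$ in place of $P$ and $c_\ve(\cdot)$ in place of $\om_{(\cdot)}$. \qed

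\section{Proof of Corollary \ref{c.concave}}

The argument for \eqref{e.concave} is in the spirit of the Hyers--Ulam theorem on approximately convex functions \cite{HU52}. Fix integers $0\le i<j$. Let $\ell$ be the affine function with $\ell(i)=\om_i$ and $\ell(j)=\om_j$, and let $\sigma$ be its slope. Put $e(l)=\om_l-\ell(l)$, and let $k$ minimize $e$ on $\{i,\dots,j\}$. Since $e(i)=e(j)=0$, we may take $k<j$. Set
\[
(p,q)=\begin{cases}(i,\ 2k+1-i)&\text{if }2k+1\le i+j,\\ (2k+1-j,\ j)&\text{otherwise.}\end{cases}
\]
Then $i\le p\le k<q\le j$ and $p+q=2k+1$, and $e$ vanishes at $p$ or at $q$. So \eqref{e.four} with $m=k$ gives
\[
e(k)+\sigma\le e(p)+e(q)+\sigma\le2e(k)+\om_1 .
\]
Thus $e\ge\sigma-\om_1$ on $\{i,\dots,j\}$. Equivalently, $\ell(l+1)\le\om_l+\om_1$ for $i\le l\le j$.

The number $\hat\om(l+1)$ is the supremum of $\ell(l+1)$ over all chords with $i\le l<j$. Hence $\hat\om(l+1)\le\om_l+\om_1$. A non-negative concave function on $[0,\infty)$ is non-decreasing, so \eqref{e.concave} follows.

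By \eqref{e.concave} and \eqref{e.weyl}, $\hat\om(x)\sim\alpha x^{1/(n+1)}$ as $x\to\infty$. By concavity, the right derivative $\hat\om'(x)$ lies between the difference quotients of $\hat\om$ on $[x,(1+\tau)x]$ and on $[(1-\tau)x,x]$. Letting $x\to\infty$ and then $\tau\to0$, we find
\[
\hat\om'(x)\sim\frac\alpha{n+1}\,x^{-\frac n{n+1}} .
\]
Integrating from $p$ to $q$, and using $0\le\hat\om(l)-\om_l\le\om_1$, gives \eqref{e.short}. If $\om_q=\om_p$ and $\eta<\alpha$, then \eqref{e.short} gives $q^{1/(n+1)}\le p^{1/(n+1)}+\om_1/(\alpha-\eta)$. Raising this to the power $n+1$ proves the last assertion. \qed

\section{Proof of Theorem \ref{t.weyl}}

Write $d=n+1$ and $a=a(n)$. The proof has three parts. It refines the cutting and gluing scheme of \cite{LMN18}, and the new input is Proposition \ref{p.double}.

\textbf{Part 1.} We compare the widths of a region with those of its pieces. The first lemma restates two tools from \cite{Gro03,Gut09,LMN18} in terms of \eqref{e.def}.

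\begin{lem}\label{l.cut}
\begin{itemize}
\item[(a)] If $\Om_1,\dots,\Om_N\subset\Om$ are disjoint regions and $\sum p_i\le p$, then $\om_p(\Om)\ge\sum\om_{p_i}(\Om_i)$.
\item[(b)] Let $U_1,\dots,U_N$ be disjoint regions with Lipschitz boundary, in the same manifold as $\Om$, that cover $\Om$ up to a null set. Then $\om_p(\Om)\le\om_p\big(\bigcup U_i\big)+\sum\cH^n(\partial U_i)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $\Phi$ be an odd map on $\tx\in\cK_p$, and suppose that $\max P\circ\Phi<\sum\om_{p_i}(\Om_i)$. Then the open sets $\{x:P(\Phi(x)\cap\Om_i,\Om_i)<\om_{p_i}(\Om_i)\}$ cover $\tx$. After subdivision they contain invariant subcomplexes $\tx_i$ that still cover $\tx$. By \eqref{e.def}, $\tx_i\notin\cK_{p_i}$ for every $i$. This contradicts \eqref{e.LS}.

(b) Let $E\in\cC(U_i)$. By the trace theorem \cite[Theorem 3.87 and Corollary 3.89]{AFP00}, the perimeter of $E$ in the ambient manifold exceeds $P(E,U_i)$ by the $L^1$ norm of the trace of $\chi_E$. This norm is at most $\cH^n(\partial U_i)$, and also at most $C(|E|+P(E,U_i))$. So $E\mapsto E\cap\Om$ is a continuous map $\cC(\bigcup U_i)\to\cC(\Om)$ that commutes with complements. It raises perimeter by at most $\sum\cH^n(\partial U_i)$.
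\end{proof}

\begin{rmk}\label{r.sharp}
We can now see that \eqref{e.sub} is sharp; compare the cylindrical Weyl law in \cite{Son23}. Let $M$ be a rotationally symmetric sphere that contains the cylinder $S^n\times(0,NL)$, and whose parallels have area at most $\beta=\cH^n(S^n)$. Then $\om_1\le\beta$, so $\om_p\le p\beta$ by \eqref{e.sub}.

Every odd loop in $\cC(S^n\times(0,L))$ contains a set $E$ of half volume. Let $\varphi(t)$ be the fraction of $S^n\times\{t\}$ that lies in $E$. If $P(E)\le\beta$, the isoperimetric inequality on $S^n$ gives $\int\min\{\varphi,1-\varphi\}\,dt\le C$. Hence $\varphi$ has essential oscillation at least $1-O(1/L)$, and so $P(E)\ge(1-O(1/L))\beta$. By Lemma \ref{l.cut}(a), $\om_p\to p\beta$ as $L\to\infty$, for every $p\le N$. Thus $\om_{k+m}/(\om_k+\om_m)\to1$ for $1\le k+m\le N$.
\end{rmk}

For a bounded open set $\Om\subset\R^d$, let $\Om^{(N)}$ denote a union of $N$ disjoint translates of $\Om$.

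\begin{pro}\label{p.double}
If $N$ is a power of $2$, then for all $k\ge0$,
\[
\om_{N(k+1)-1}\big(\Om^{(N)}\big)\le N\om_k(\Om)+(N-1)\om_1(\Om).
\]
\end{pro}

\begin{proof}
First let $N=2$, and identify $\cC(\Om^{(2)})$ with $\cC(\Om)\times\cC(\Om)$. Choose $\tx\in\cK_k$ and an odd map $\Phi$ on it with $P\circ\Phi\le\om_k(\Om)+\de$. Let $\Lambda$ be the path given by Proposition \ref{p.path}. Consider the map
\[
(x,y,t)\mapsto\Big(A\big(\Phi(x),\Phi(-y),\Lambda(t)\big),\ B\big(\Phi(x),\Phi(-y),\Lambda(t)\big)\Big).
\]
By \eqref{e.ends}, it equals $(\Phi(x),\Phi(y))$ at $t=0$ and $(\Phi(-y),\Phi(x))$ at $t=1$. So it is an odd map on $T(\tx)$, which lies in $\cK_{2k+1}$ by Lemma \ref{l.join}. By Proposition \ref{p.pair}, its perimeter is at most $2\om_k(\Om)+\om_1(\Om)+3\de$. This proves the case $N=2$.

Running $\Lambda$ in one copy of $\Om$ after another shows that $\om_1(\Om^{(N)})\le\om_1(\Om)$. Apply the case $N=2$ to $\Om^{(N)}$, with $N(k+1)-1$ in place of $k$. This gives
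\[
\om_{2N(k+1)-1}\big(\Om^{(2N)}\big)\le2\,\om_{N(k+1)-1}\big(\Om^{(N)}\big)+\om_1(\Om),
\]
and the proposition follows by induction.
\end{proof}

\textbf{Part 2.} We treat parallelepipeds and flat tori. The upper bound in the next proposition is P\'olya's tiling argument \cite{Pol61}, which is implicit in \cite{LMN18}.

\begin{pro}\label{p.box}
For every open parallelepiped $Q\subset\R^d$ and every $p\ge0$,
\[
a|Q|^{n/d}(p+1)^{1/d}-\om_1(Q)-\cH^n(\partial Q)\le\om_p(Q)\le a|Q|^{n/d}p^{1/d}.
\]
\end{pro}

\begin{proof}
Let $\mathbb T$ be the flat torus with fundamental domain $Q$. Cut $Q$ into $2^d$ congruent parallelepipeds, and view them in $\mathbb T$. Lemma \ref{l.cut} gives
\begin{equation}\label{e.torus}
\om_p(Q)\le\om_p(\mathbb T)\le\om_p(Q)+2\cH^n(\partial Q).
\end{equation}
So \eqref{e.weyl} for $\mathbb T$ implies that $\om_p(Q)p^{-1/d}\to a|Q|^{n/d}$.

Let $J$ be a power of $2$, and let $N=J^d$. The dilate $JQ$ is tiled by $N$ translates of $Q$, and $\om_l(JQ)=J^n\om_l(Q)$ for every $l$. By Lemma \ref{l.cut}(a), $N\om_p(Q)\le J^n\om_{Np}(Q)$. By Lemma \ref{l.cut}(b) and Proposition \ref{p.double},
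\[
J^n\om_{N(p+1)-1}(Q)\le N\big(\om_p(Q)+\om_1(Q)+\cH^n(\partial Q)\big).
\]
Divide both inequalities by $N$, and let $J\to\infty$.
\end{proof}

Together with \eqref{e.torus}, this proves the theorem for flat tori. Note also that for a cube of side $s$, the error $\om_1(Q)+\cH^n(\partial Q)$ equals $C_ns^n$ for a dimensional constant $C_n$.

\textbf{Part 3.} Now let $M$ be arbitrary, and let $V=\vol(M,g)$. From here on, constants depend only on $(M,g)$.

Fix a smooth triangulation of $M$. In each top simplex, the set where a given barycentric coordinate is the largest is a smoothly embedded copy of $[0,1]^d$. Let $r$ be a small power of $1/2$, and cut each of these cubes into cubes of side $r$. We obtain at most $Cr^{-d}$ disjoint Lipschitz regions $U_i$ that cover $M$ up to a null set. They have diameter at most $Cr$, and $\sum\cH^n(\partial U_i)\le Cr^{-1}$.

Let $D_i\subset\R^d$ be the image of $U_i$ in normal coordinates centered at a point of $U_i$. Translate the $D_i$ so that their closures are disjoint, and put $D=\bigcup D_i$. In these coordinates, the metric on $U_i$ differs from the Euclidean one by $O(r^2)$. So volumes and perimeters change by factors $1+O(r^2)$. Hence $|D|=V+O(r^2)$, and Lemma \ref{l.cut} gives
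\begin{equation}\label{e.flatten}
(1-Cr^2)\,\om_p(D)\le\om_p(M)\le(1+Cr^2)\,\om_p(D)+Cr^{-1}.
\end{equation}

Each $\partial D_i$ is covered by $2d$ uniformly Lipschitz images of an $n$-cube of side $r$. So for dyadic $s\le r$, at most $Cr^{-1}s^{-n}$ closed dyadic cubes of side $s$ meet $\partial D$.

Consider the open dyadic cubes that have side between $r^3$ and $r$ and closure contained in $D$. Let $\cQ^-$ be the family of maximal such cubes. Let $\cQ^+$ consist of $\cQ^-$ together with the open dyadic cubes of side $r^3$ whose closure meets $\partial D$. The cubes of $\cQ^+$ are disjoint, and they cover $D$ up to a null set.

If a cube of $\cQ^-$ has side less than $r$, then the closure of its parent meets $\partial D$. There are at most $|D|r^{-d}$ cubes of side $r$ in $\cQ^-$. Hence $\cQ^+$ contains at most $Cr^{-1}s^{-n}$ cubes of each side $s$. Writing $s_Q$ for the side of $Q$ and $D^\pm=\bigcup\cQ^\pm$, we get
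\begin{equation}\label{e.whitney}
\sum_{Q\in\cQ^+}s_Q^n\le Cr^{-1}\log\frac1r,\qquad|D^\pm|=V+O(r^2).
\end{equation}

For the lower bound, put $p_Q=\lfloor p|Q|/|D^-|\rfloor$ for $Q\in\cQ^-$. Lemma \ref{l.cut}(a), Proposition \ref{p.box} and \eqref{e.whitney} give
\[
\om_p(D)\ge\sum_{Q\in\cQ^-}\Big(a|Q|^{n/d}\Big(\frac{p|Q|}{|D^-|}\Big)^{1/d}-C_ns_Q^n\Big)\ge a|D^-|^{n/d}p^{1/d}-Cr^{-1}\log\frac1r .
\]

For the upper bound, observe that the cubes in $r^{-2d}$ copies of $D^+$ can be rearranged to tile a whole number $K$ of cubes of side $r$. So the cubes in $J=r^{-2d}K^{d-1}$ copies of $D^+$ can be rearranged to tile a single cube $Q_0$. Rearranging the components of a region does not change its widths. By Lemma \ref{l.cut}(a) and Proposition \ref{p.box},
\[
J\om_p(D^+)\le\om_{Jp}(Q_0)\le a\big(J|D^+|\big)^{n/d}(Jp)^{1/d}=J\,a|D^+|^{n/d}p^{1/d}.
\]
Lemma \ref{l.cut}(b) and \eqref{e.whitney} then give
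\[
\om_p(D)\le a|D^+|^{n/d}p^{1/d}+Cr^{-1}\log\frac1r .
\]

Combining the two bounds with \eqref{e.flatten} and \eqref{e.whitney}, we obtain
\[
\big|\om_p(M)-aV^{n/d}p^{1/d}\big|\le C\Big(r^2p^{1/d}+r^{-1}\log\frac1r\Big).
\]
For large $p$, choose $r$ with $r^3$ comparable to $p^{-1/d}\log p$. Both terms are then $O\big(p^{1/(3d)}(\log p)^{2/3}\big)$. The finitely many remaining values $p\ge2$ are covered by enlarging $C$. \qed

\begin{thebibliography}{MPPP07}
\small

\bibitem[AFP00]{AFP00} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[CM23]{CM23} O. Chodosh and C. Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. IH\'ES \textbf{137} (2023).

\bibitem[DH26]{DH26} A. De Rosa and A. Halavati, \emph{The anisotropic Weyl law and Grassmannian equidistribution}, arXiv:2610.18599.

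\bibitem[Dey20]{Dey20} A. Dey, \emph{A sub-additive inequality for the volume spectrum}, arXiv:2006.12468.

\bibitem[Dey22]{Dey22} A. Dey, \emph{A comparison of the Almgren--Pitts and the Allen--Cahn min-max theory}, Geom. Funct. Anal. \textbf{32} (2022).

\bibitem[GG18]{GG18} P. Gaspar and M. A. M. Guaraco, \emph{The Allen--Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations \textbf{57} (2018).

\bibitem[Gro88]{Gro88} M. Gromov, \emph{Dimension, non-linear spectra and width}, Lecture Notes in Math. 1317, Springer, 1988.

\bibitem[Gro03]{Gro03} M. Gromov, \emph{Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. \textbf{13} (2003).

\bibitem[Gua18]{Gua18} M. A. M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. \textbf{108} (2018).

\bibitem[Gut09]{Gut09} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. \textbf{18} (2009).

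\bibitem[GL25]{GL25} L. Guth and Y. Liokumovich, \emph{Parametric inequalities and Weyl law for the volume spectrum}, Geom. Topol. \textbf{29} (2025).

\bibitem[Hut22]{Hut22} M. Hutchings, \emph{An elementary alternative to ECH capacities}, Proc. Natl. Acad. Sci. USA \textbf{119} (2022).

\bibitem[HU52]{HU52} D. H. Hyers and S. M. Ulam, \emph{Approximately convex functions}, Proc. Amer. Math. Soc. \textbf{3} (1952).

\bibitem[IMN18]{IMN18} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. \textbf{187} (2018).

\bibitem[LMN18]{LMN18} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. \textbf{187} (2018).

\bibitem[MN17]{MN17} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. \textbf{209} (2017).

\bibitem[MN21]{MN21} F. C. Marques and A. Neves, \emph{Morse index of multiplicity one min-max minimal hypersurfaces and topology}, Adv. Math. \textbf{378} (2021).

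\bibitem[MK26]{MK26} J. Marx-Kuo, \emph{The $p$-widths of the hemisphere}, arXiv:2603.17734.

\bibitem[MPPP07]{MPPP07} M. Miranda Jr., D. Pallara, F. Paronetto and M. Preunkert, \emph{Heat semigroup and functions of bounded variation on Riemannian manifolds}, J. Reine Angew. Math. \textbf{613} (2007).

\bibitem[P\'ol61]{Pol61} G. P\'olya, \emph{On the eigenvalues of vibrating membranes}, Proc. London Math. Soc. \textbf{11} (1961).

\bibitem[Son23]{Son23} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. \textbf{197} (2023).

\bibitem[Sun26]{Sun26} A. Sun, \emph{Widths of two-dimensional tori and their finite quotients}, arXiv:2611.41775.

\bibitem[Wu26]{Wu26} X. Wu, \emph{Weyl law for the $p$-width of $k$-cycles}, arXiv:2612.08553.

\end{thebibliography}

\end{document}
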